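# Essential Singularities of the Three-Body Problem in Complex Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Painlevé, every singularity of the three-body problem on the real time axis is a collision. We prove that this fails in complex time, for all masses and for typical escaping solutions. Almost every real hyperbolic or hyperbolic-elliptic solution, in the plane or in space, has an essential noncollision singularity over every point of the complex time plane, at the end of a path of finite length. The theorems of Sundman and von Zeipel fail at the same points. The proof accelerates a given solution by its monodromy around near binary collisions.

## 1. Introduction

In this paper we show that three bodies suffice for a noncollision singularity when time is allowed to be complex. On the real axis such singularities need at least four bodies, and the known examples come from very carefully selected initial conditions. In complex time almost no selection is needed. A solution has infinitely many branches, and the choice of the branch does the work that the choice of the initial condition does on the real axis.

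### 1.1. Statements of results

Let $d=2$ or $3$. We consider
$$\ddot q_j=\sum_{k\ne j}m_k\frac{q_k-q_j}{r_{jk}^3},\qquad r_{jk}^2=(q_j-q_k)\cdot(q_j-q_k),\qquad j=1,2,3,$$
with the center of mass at the origin. The dot is the complex bilinear product on $\mathbb C^d$. A solution *continues* along a path in the complex time plane if the $q_j$ and the $r_{jk}$ continue holomorphically and no $r_{jk}$ vanishes.

**Theorem 1.1.** *For any positive masses there is a nonempty Zariski open set $\mathcal V$ of complex velocities with the following property. Suppose that a solution continues to a half-line in $\mathbb C$ along which its velocity tends to a point of $\mathcal V$. Then for every $t_*\in\mathbb C$ there are three paths of finite length from the initial time to $t_*$, along which the solution continues except at the end point, and which behave as follows at the end point.*

1. *Along the first path, the limit points of $q=(q_1,q_2,q_3)$ fill a complex line, and each $r_{jk}^2$ accumulates at every point of the Riemann sphere.*
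2. *Along the second path, $q$ stays bounded and has no limit.*
3. *Along the third path $q\to0$, whatever the angular momentum.*

The set $\mathcal V$ is given explicitly in Definition 2.2.

Our second result concerns real solutions defined for $t\ge0$. Such a solution is *hyperbolic* if the three velocities have distinct limits as $t\to+\infty$. It is *hyperbolic-elliptic* if the distance between two bodies stays bounded and the velocity of the third body relative to their center of mass has a nonzero limit.

**Theorem 1.2.** *For any positive masses, the conclusions of Theorem 1.1 hold for every real hyperbolic or hyperbolic-elliptic solution outside a set of initial conditions of Lebesgue measure zero.*

Almost every solution of positive energy is of one of these two types, and the hyperbolic-elliptic solutions of negative energy form a set of positive measure [C2, AKN]. An exceptional set is needed: the homographic solutions are governed by Kepler's equation and have only algebraic branch points.

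Our paths intersect themselves, and we make no claim about straight lines or simple arcs. The first two are obtained from the third by inserting excursions of summable length. So all three approach the same boundary point of the Riemann surface of the solution.

### 1.2. Backgrounds and perspectives

Three classical theorems govern the real singularities. Painlevé [P] proved that for three bodies the positions converge at a singular time. Sundman [Su] proved that total collapse forces zero angular momentum. Von Zeipel [Z] proved, for any number of bodies, that positions which stay bounded up to a singular time converge. The three items of Theorem 1.1 show that none of these theorems extends to paths of finite length in complex time.

For more bodies, real noncollision singularities were constructed by Xia [Xi], Gerver [G], Xue [X] and Gerver, Huang and Xue [GHX], following the work of Mather and McGehee [MM]. They have measure zero for four bodies [Sa], and this is expected in general (see [DQ]).

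In complex time, $r_{jk}$ can vanish while $q_j\neq q_k$. The local study of such points goes back to Chazy [C1]. Triple collisions give branch points with generally irrational exponents [Si], at which the positions still converge. The monodromy along particular solutions has been used to prove nonintegrability [T]. To our knowledge, it was not known whether the general solution has singularities at which the positions have no limit.

The condition of finite length is the standard one in this subject. Shimomura [Sh], Filipuk and Halburd [FH] and Kecker [K] found large classes of equations whose movable singularities along paths of finite length are all algebraic. Paths of infinite length can lead to other singularities even for such equations [FH]. Theorem 1.2 shows that the three-body problem lacks this *quasi-Painlevé property*, even at nonzero angular momentum.

We use two ingredients from earlier work. One is Chazy's expansion of hyperbolic motions [C2]; see [DMMY, FKM] for modern treatments and [DMMY] for weak scattering near infinity. The other is the scheme of [G, X, GHX], in which an acceleration near collision alternates with a renormalization.

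Our acceleration mechanism is as follows. Because of the logarithm in Chazy's expansion, a loop around $t=\infty$ shifts the bodies without changing their velocities. Many such loops aim two bodies at each other. A loop around one of the two branch points of the resulting near collision turns their relative velocity through a complex angle. Complex rotations preserve the energy but can double all the velocities. We shall see that the $n$-th doubling takes $O(2^{15n/8})$ loops of length $O(4^{-n})$, so the total length is finite.

The paper is organized as follows. Section 2 introduces the coordinates. In Section 3 we describe a limit model, state three propositions and deduce Theorem 1.1. Theorem 1.2 is proved in Section 4. Section 5 estimates the elementary continuations, and Sections 6 and 7 prove the three propositions. Two preliminary lemmas are proved in the appendices.

## 2. The coordinates

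We normalize $m_1+m_2+m_3=1$. The triple $(j,k,l)$ is always a cyclic permutation of $(1,2,3)$, and $i=\sqrt{-1}$. We write $|\cdot|$ for Hermitian norms.

### 2.1. The sides of the triangle

Put $x_j=q_k-q_l$, $r_j=r_{kl}$ and $\mu_j=m_km_l$. The configuration space is
$$E=\{x\in(\mathbb C^d)^3:\ x_1+x_2+x_3=0\}.$$
For $w\in\mathbb C^d$ and $s\in\mathbb C^3$, define $\iota_j(w)\in E$ and a linear map $A(s)$ of $E$ by
$$\iota_j(w)_n=(\delta_{jn}-m_n)w,\qquad A(s)x=\sum_j s_j\,\iota_j(x_j).$$
Note that $A(1,1,1)=\mathrm{Id}$. Writing $r^{-3}=(r_1^{-3},r_2^{-3},r_3^{-3})$, Newton's equations are the case $\varepsilon=1$ of
$$\ddot x=\varepsilon F(x),\qquad F(x)=-A(r^{-3})x.\tag{2.1}$$
The Jacobi vector complementary to $x_j$ is
$$\xi_j(x)=\frac{m_lx_k-m_kx_l}{m_k+m_l}.$$
It vanishes on the image of $\iota_j$. If $x_j=0$, then $x_k=-x_l=\xi_j(x)$.

### 2.2. The coordinates at infinity

For $v\in E$ put $\omega_j=v_j\cdot v_j$. We consider triples $(a,v,u)\in E\times E\times\mathbb C^3$ with $u_j^2=\omega_j\neq0$. The following lemma is proved in Appendix A.

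**Lemma 2.1.** *Let $(a,v,u)$ range over a compact set of such triples, let $T$ be large, and let $0<\varepsilon\le1$.*

1. *On the sector $|t|\ge T$, $|\arg t|\le3\pi$ of the logarithmic cover, (2.1) has a solution $X_\varepsilon(a,v,u)$ with $r_j/t\to u_j$ and*
$$x=a+tv+\varepsilon\log t\;A(u^{-3})v+y,\qquad |y|+|t\dot y|\le C\varepsilon\,\frac{\log|t|}{|t|}.\tag{2.2}$$
2. *If the velocity of a solution tends to $v$ along a half-line, with all $\omega_j\neq0$, then far out on the half-line the solution coincides with some $X_\varepsilon(a,v,u)$.*
3. *Let $\varepsilon$ and $\rho$ be small. A solution with $(x,\dot x)(T)$ within $\rho$ of $(a+Tv,v)$ is some $X_\varepsilon(a',v',u')$ with $|a'-a|+|v'-v|\le C(\rho+\varepsilon)$.*

We call $X_\varepsilon(a,v,u)$ an *end*. Its energy and angular momentum are
$$h(v)=\tfrac12\sum_j\mu_j\omega_j,\qquad c(a,v)=\sum_j\mu_j\,a_j\wedge v_j .$$
Both are preserved by continuation.

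We say that an end *leads to* another *at cost $L$* if its germ at $T$ continues to the germ of the other along a closed path of length at most $L$. On all the paths used for this purpose, $t$ and $x$ will be bounded uniformly in $\varepsilon$.

Comparing expansions gives two exact formulas. One turn around the circle $|t|=T$ has the effect
$$(a,v,u)\mapsto\big(a\pm2\pi i\varepsilon A(u^{-3})v,\ v,\ u\big).\tag{2.3}$$
For $\alpha,\chi>0$, the *rescaling* $\mathcal R_{\alpha,\chi}x(t)=\alpha x(t/\chi)$ sends $X_\varepsilon(a,v,u)$ to $X_{\tilde\varepsilon}(\tilde a,\tilde v,\tilde u)$, where
$$\tilde\varepsilon=\frac{\alpha^3}{\chi^2}\,\varepsilon,\qquad(\tilde v,\tilde u)=\frac\alpha\chi\,(v,u),\qquad\tilde a=\alpha a-\tilde\varepsilon\log\chi\;A(\tilde u^{-3})\tilde v.\tag{2.4}$$

### 2.3. The generic velocities

The *roots of side $j$* of the free motion $a+tv$ are the two zeros of the polynomial $(a_j+tv_j)\cdot(a_j+tv_j)$. Let $G=\omega_1\omega_2-(v_1\cdot v_2)^2$.

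**Definition 2.2.** The set $\mathcal V$ consists of the $v\in E$ such that

- (i) $G\neq0$, and $\omega_j\ne0$ and $\xi_j(v)\cdot\xi_j(v)\neq0$ for all $j$;
- (ii) for each of the eight choices of $u$, the six roots of the free motion $A(u^{-3})v+tv$ are distinct.

This is a Zariski open cone, since the product of the eight discriminants in (ii) is a rational function of $v$.

The components of $v\in\mathcal V$ span a plane $\Pi(v)\subset\mathbb C^d$ on which the dot product is nondegenerate. For such a plane $\Pi$, put
$$Q(\Pi,h)=\{v\in\mathcal V:\ \Pi(v)=\Pi,\ h(v)=h\}.$$
This is a Zariski open subset of the smooth part of an irreducible quadric in $\mathbb C^4$. When nonempty, it is a connected complex manifold of dimension three. The next lemma is proved in Appendix B.

**Lemma 2.3.** *The set $Q(\Pi,0)$ is nonempty for every nondegenerate plane $\Pi$.*

On $\mathcal V$ we define
$$\nu_j=v_k-\frac{v_j\cdot v_k}{\omega_j}\,v_j,\qquad Y_j(v)=\iota_j(\nu_j).$$
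Then $\nu_j\cdot v_j=0$ and $\nu_j\cdot\nu_j=G/\omega_j$. The derivatives along the vector field $Y_j$ are
$$Y_j\omega_j=0,\qquad Y_j\omega_k=-2m_k\,\nu_j\cdot\nu_j,\qquad Y_j\omega_l=2m_l\,\nu_j\cdot\nu_j.\tag{2.5}$$

If $w_1,w_2,w_3$ are pairwise independent, then the vectors $\iota_j(w_j)$ are independent. Indeed, $\sum s_j\iota_j(w_j)=0$ makes $\sum s_jw_j$ a multiple of each $w_n$, hence zero, and then $s=0$. In particular $Y_1,Y_2,Y_3$ form a basis of the tangent space of $Q(\Pi,h)$, and $s\mapsto A(s)v$ is injective.

Next, $c(\iota_j(w),v)=\mu_j\,w\wedge v_j$. Since $d\le3$, the map $a\mapsto c(a,v)$ is onto $\Lambda^2\mathbb C^d$. Its kernel has dimension three and is therefore $\{A(s)v:s\in\mathbb C^3\}$. Let $A(s(a,v))v$ be the Hermitian projection of $a$ to this kernel. Locally uniformly in $v$, we have
$$|a-A(s(a,v))v|\le C|c(a,v)|.\tag{2.6}$$

Finally, write $a_j+tv_j=b+(t-\tau)v_j$ with $b\cdot v_j=0$. We call $b$ the *impact vector* and $\tau$ the *collision time* of side $j$. For $a=A(s)v$ we have
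$$b=-m_j(s_k-s_l)\,\nu_j.\tag{2.7}$$
We say that $s$ is *aimed at $j$* if $s_k=s_l\neq s_j$. In that case $b=0$, and
$$\tau=-s_k-(1-m_j)(s_j-s_k),\qquad A(s)\,\iota_j(w)=-\tau\,\iota_j(w)\quad\text{for all }w.\tag{2.8}$$
At time $\tau$ the other two sides equal $\pm(1-m_j)(s_j-s_k)\xi_j(v)$. So by (i), *the double root $\tau$ of side $j$ is not a root of another side.*

## 3. The limit model and proof of Theorem 1.1

### 3.1. The limit model

For $v\in\mathcal V$ let
$$\mathcal S(v)=\{\sigma\in\mathbb C^3:\ u_j^3\sigma_j\in i\mathbb R\text{ for all }j\}.$$
We identify the class of $s$ in $\mathbb C^3/\mathcal S(v)$ with the three real lines
$$\mathcal L_j=s_j+iu_j^{-3}\,\mathbb R\subset\mathbb C .$$
We call $s$ *nonconcurrent* at $v$ if these lines have no common point.

The lines $\mathcal L_k$ and $\mathcal L_l$ have the same direction exactly when $(\omega_k/\omega_l)^3>0$. Let $\mathcal V'$ be the set of $v\in\mathcal V$ for which the three directions are not all equal, and $\mathcal V''$ the set for which they are pairwise distinct. By (2.5), $\mathcal V''$ is dense in each $Q(\Pi,h)$.

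A *move* of type $j$ and time $\theta\in\mathbb C$ is a solution $v(\lambda)\in\mathcal V$, $0\le\lambda\le1$, of $dv/d\lambda=\theta Y_j(v)$ along which $\mathcal L_k$ and $\mathcal L_l$ keep distinct directions.

A move *carries* a triple of lines as follows. The line $\mathcal L_j$, whose direction is constant by (2.5), stays fixed. The other two lines turn about their common point. In other words, we choose a representative $s$ aimed at $j$ and keep it constant. This is a real linear isomorphism of the spaces $\mathbb C^3/\mathcal S(v)$, and it sends the class of $(z,z,z)$ to the class of $(z,z,z)$.

A *chain* is a finite succession of moves. It stays in one set $Q(\Pi,h)$.

**Lemma 3.1.** *Consider a chain from $v^0$ to $v^1\in\mathcal V''$. Let $\tilde v^0,\tilde v^1$ be close to $v^0,v^1$ and have the same plane and the same energy as each other. Then they are joined by the moves with the same types and times, followed by three short moves. The times of the short moves depend continuously on $(\tilde v^0,\tilde v^1)$ and vanish at $(v^0,v^1)$. The map on triples of lines depends continuously on $(\tilde v^0,\tilde v^1)$.*

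*Proof.* The conditions defining a move are open, and all three types are allowed near $v^1$. Since the $Y_j$ span the tangent spaces of the sets $Q(\Pi,h)$, the implicit function theorem applies. ∎

The next proposition is proved in Section 7.

**Proposition 3.2.** *Let $v^0,v^1\in\mathcal V'\cap Q(\Pi,h)$, and let $s^0,s^1$ be nonconcurrent at $v^0,v^1$ respectively. Then some chain from $v^0$ to $v^1$ carries the lines of $s^0$ to those of $s^1$ or of $-s^1$.*

### 3.2. The shadowing estimate

From now on we write
$$\delta=\varepsilon^{1/8},\qquad\kappa=\varepsilon^{7/8}.$$
The following two propositions are proved in Section 6.

**Proposition 3.3.** *Suppose that a chain from $v^0$ to $v^1$ carries the lines of $s^0$ to those of $s^1$. Let $\varepsilon$ and $\rho=|v-v^0|+|a-A(s^0)v^0|$ be small. Then $X_\varepsilon(a,v,u)$ leads at cost $C\varepsilon^{-15/8}$ to an end $X_\varepsilon(a',v',u')$ with*
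$$|v'-v^1|\le C(|v-v^0|+\delta),\qquad|a'-A(s^1)v^1|\le C(\rho+\delta).$$
*The constant and the smallness conditions are locally uniform in $v^0,s^0,s^1$ and in the times of the moves.*

**Proposition 3.4.** *Consider an end with velocity in $\mathcal V$. There are $v^0\in\mathcal V'$ and $s^0$, nonconcurrent at $v^0$, with the following property. For every $\rho>0$, some rescaling of some continuation of the given end is an end $X_\varepsilon(a,v,u)$ with*
$$\varepsilon+|v-v^0|+|a-A(s^0)v^0|<\rho .$$

### 3.3. Proof of Theorem 1.1

We translate time so that $t_*=0$. All rescalings fix this point. By Lemma 2.1(2), the solution continues to an end with velocity in $\mathcal V$. Let $v^0,s^0$ be given by Proposition 3.4, and let $\Pi=\Pi(v^0)$.

*1. The admissible ends.* By Lemma 2.3 we can fix $v_*\in\mathcal V''\cap Q(\Pi,0)$. Fix $s_*$ nonconcurrent at $v_*$. Let $K$ be the union of the two closed balls of radius $\rho_*$ about $\pm s_*$, where $\rho_*$ is so small that every point of $K$ is nonconcurrent at $v_*$.

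Given a small $\rho_1$, we call $X_\varepsilon(a,v,u)$ *admissible* if
$$\varepsilon\le\rho_1,\qquad|v-v_*|\le\rho_1,\qquad|c(a,v)|\le\rho_1,\qquad s(a,v)\in K .$$

*2. The renormalization.* By (2.4), the rescaling $\mathcal R_{2,4}$ halves $\varepsilon$ and $v$, divides $h$ by four and preserves $c$. We claim that, for small $\rho_1$, every admissible end leads at cost $C\varepsilon^{-15/8}$ to an end whose image $X_{\varepsilon/2}(\tilde a,\tilde v,\tilde u)$ under $\mathcal R_{2,4}$ satisfies
$$s(\tilde a,\tilde v)\in K,\qquad|\tilde v-v|\le C(|h(v)|+\delta).\tag{3.1}$$

On the velocities in a fixed plane, the function $h$ has no critical point near $v_*$. So we can choose $v^+\in Q(\Pi(v),h(v)/4)$ with $|v^+-v|\le C|h(v)|$. Then $v$ and $2v^+$ have the same energy.

For each $\hat s\in K$, Proposition 3.2 gives a chain from $v_*$ to $2v_*$ that carries the lines of $\hat s$ to those of $\pm s_*/4$. By Lemma 3.1, for all $(v,s)$ near $(v_*,\hat s)$ a nearby chain joins $v$ to $2v^+$ and carries the lines of $s$ to those of some $s^1$ with $|4s^1\mp s_*|\le\rho_*/2$. Finitely many such neighborhoods cover $\{v_*\}\times K$.

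We apply Proposition 3.3 to the chain that starts at $v$ with the lines of $s(a,v)$. By (2.6), its parameter $\rho$ is at most $C|c|$. We obtain
$$v'=2v^++O(\delta),\qquad a'=A(s^1)v'+O(|c|+\delta).$$
After rescaling, $\tilde v=v^++O(\delta)$ and $s(\tilde a,\tilde v)=4s^1+O(|c|+\delta)$. This proves (3.1) for small $\rho_1$, which we now fix.

*3. The iteration.* For large $V>0$ there is $\hat v\in Q(\Pi,h(v^0)/V^2)$ as close to $v_*$ as we wish. Proposition 3.2 gives a chain from $v^0$ to $V\hat v$ carrying the lines of $s^0$ to those of $\pm s_*$. We apply Propositions 3.4 and 3.3, and then $\mathcal R_{1/V,1}$. The result is an admissible end $X^{(0)}$ whose coupling constant $\varepsilon_0$ and distance $|v^{(0)}-v_*|$ are as small as we wish.

Repeating Step 2 gives ends $X^{(n)}$ with coupling constants $2^{-n}\varepsilon_0$, constant angular momentum, and
$$|v^{(n+1)}-v^{(n)}|\le C\big(4^{-n}|h(v^{(0)})|+2^{-n/8}\varepsilon_0^{1/8}\big).$$
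The sum of the right sides is as small as we wish. Hence all the $X^{(n)}$ are admissible, and $v^{(n)}$ converges to some $p\in\mathcal V$.

*4. The three paths.* Since $X^{(0)}$ is a rescaled continuation of the given solution, it suffices to construct the paths for $X^{(0)}$. After $n$ stages it has been continued to the germ of $2^{-n}X^{(n)}(4^nt)$ at $t=4^{-n}T$.

The next stage consists of the closed path of Step 2, scaled by $4^{-n}$, and the real segment down to $4^{-n-1}T$. Its length is at most
$$C\,4^{-n}(2^{-n}\varepsilon_0)^{-15/8}=C\varepsilon_0^{-15/8}\,2^{-n/8},$$
and along it $|t|\le C4^{-n}$ and $|x|\le C2^{-n}$. The stages together form a path of finite length that ends at $0$, along which $x\to0$. This proves item 3.

For each large $n$, we now insert an excursion from $4^{-n}T$ to a point $2^{-n}\zeta_n$, where $2^{-n}T\le|\zeta_n|\le n$. The excursion follows the circle $|t|=4^{-n}T$, then a ray, and returns the same way. Its length is $O(n2^{-n})$, so the total length remains finite. On the excursion, (2.2) gives
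$$x(t)=2^nt\,v^{(n)}+O(n2^{-n}).$$

The choice $\zeta_n=1$ proves item 2. If instead the $\zeta_n$ accumulate at every point of $\mathbb C$, then the limit points of $x$ fill the line $\mathbb Cp$. Since $p_j\cdot p_j\neq0$ for all $j$, this proves item 1. ∎

## 4. Proof of Theorem 1.2

### 4.1. The hyperbolic solutions

By Theorem 1.1, it suffices to show that the limit velocity almost never belongs to the set $Z$ of real $v\notin\mathcal V$ with all $v_j\neq0$. This set has measure zero and is a countable union of compact sets.

At time $t$ we use the coordinates
$$\Phi=\dot x,\qquad\Psi_t=x-t\dot x-\log t\;A(|\dot x_1|^{-3},|\dot x_2|^{-3},|\dot x_3|^{-3})\,\dot x .$$
This change of coordinates preserves volume. By (2.2), $\Psi_t$ is bounded along each hyperbolic solution as $t\to+\infty$.

Fix a compact set $Z_0\subset Z$ and an integer $n$. Consider the solutions for which $\Phi$ tends to a point of $Z_0$ and $|\Psi_t|\le n$ for all $t\geq n$. Given an open set $W\supset Z_0$, each of them satisfies
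$$\Phi\in W,\qquad|\Psi_t|\le n$$
at all large integer times $t$. By Liouville's theorem, the initial conditions satisfying this at a given time have measure at most $C_n\operatorname{vol}(W)$. By Fatou's lemma the same bound holds for the solutions under consideration. Since $\operatorname{vol}(W)$ is arbitrarily small, they form a null set.

### 4.2. The hyperbolic-elliptic solutions

Suppose that $x_3$ is bounded, and put $\xi=\xi_3(x)$, so that $\dot\xi\to\eta\neq0$. We have
$$\ddot x_3=-(1-m_3)\frac{x_3}{r_3^3}+O(r_3t^{-3}),\qquad\ddot\xi=-\frac{\xi}{|\xi|^3}+O(t^{-3}).$$

The Kepler energy $\mathcal E=\frac12|\dot x_3|^2-(1-m_3)/r_3$ is bounded, by conservation of the total energy. Hence $r_3|\dot x_3|$ is bounded. It follows that $\mathcal E$, the angular momentum of the pair and its Laplace vector have derivatives $O(t^{-3})$, so they converge. The limit of $\mathcal E$ is negative, because $r_3$ is bounded and
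$$\frac{d^2}{dt^2}\frac{r_3^2}2=2\mathcal E+\frac{1-m_3}{r_3}+o(1).$$

Suppose that the limit ellipse has eccentricity $e\in(0,1)$. Let $R$ be its semimajor axis, $\mathsf n$ its mean motion and $\mathbf e,\mathbf f$ unit vectors along its axes. Starting from the apocenter, the Kepler motion continues along the imaginary time axis:
$$t=\frac{i(\psi+e\sinh\psi)}{\mathsf n},\qquad x_3=-R(\cosh\psi+e)\,\mathbf e-iR\sqrt{1-e^2}\,\sinh\psi\;\mathbf f,\qquad\psi\ge0 .$$
Here $r_3=R(1+e\cosh\psi)>0$. The velocity tends to
$$v_3=\frac{\mathsf nR}{e}\big(i\,\mathbf e-\sqrt{1-e^2}\;\mathbf f\big),\qquad v_3\cdot v_3=-\mathsf n^2R^2 .$$
We complete $v_3$ to a vector $v\in E$ by requiring $\xi_3(v)=\eta$.

*Step 1: almost always $0<e<1$ and $v\in\mathcal V$.* The group $SO(d)$ is Zariski dense in $SO(d,\mathbb C)$, which acts transitively on each complex sphere of nonzero radius. So by rotating and scaling any one ellipse and varying $\eta$, we obtain a Zariski dense set of vectors $v$. By analyticity, the triples $(x_3,\dot x_3,\eta)$ with $\mathcal E<0$ for which $e\in\{0,1\}$ or $v\notin\mathcal V$ form a null set.

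We repeat the argument of Section 4.1. Now $\Phi$ consists of $\dot\xi$ and the three Kepler integrals of the pair, and
$$\Psi_t=\xi-t\dot\xi-\log t\;\dot\xi/|\dot\xi|^3 .$$
Integrating the equation for $\xi$ shows that $\Psi_t$ is bounded. We replace $\operatorname{vol}$ by the image under $\Phi$ of the Lebesgue measure in $(x_3,\dot x_3,\dot\xi)$, which is locally finite where $\mathcal E<0$. The exceptional values of $\Phi$ form a relatively closed null set, and the claim follows.

*Step 2: the continuation to a half-line.* Assume that $0<e<1$ and $v\in\mathcal V$. Define $z\in E$ by $z_3=0$ and $\xi_3(z)=\eta$, so that $x(t)/t\to z$. There are real times $t_n\to\infty$ at which $(x_3,\dot x_3)$ tends to the apocenter state of the limit ellipse.

For $j=1,2$ we have $z_j\cdot z_j=\eta\cdot\eta\neq0$ and $\omega_j\neq0$. Avoiding finitely many directions, we choose $\zeta$ with $\operatorname{Im}\zeta>0$ such that
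$$|(\alpha z_j+\lambda\zeta v_j)\cdot(\alpha z_j+\lambda\zeta v_j)|\ge C^{-1}(\alpha+\lambda)^2\qquad(\alpha,\lambda\ge0,\ j=1,2).$$

Let $\rho$ be small. Take $S$ large and then $n$ large. By continuous dependence, the solution continues along the segment from $t_n$ to $t_n+iS$. At the end of this segment,
$$|\dot x-v|\le\rho,\qquad|x_3-iSv_3|\le\rho S,\qquad|x-t_nz|\le\rho\,t_n .$$

We go on along the half-line $t=t_n+iS+\lambda\zeta$, $\lambda\ge0$. As long as $|\dot x-v|\le2\rho$, we have
$$x_3=(iS+\lambda\zeta)v_3+O(\rho(S+\lambda)),\qquad x_j=t_nz_j+\lambda\zeta v_j+O(\rho(t_n+\lambda))\quad(j=1,2).$$
Consequently no $r_j$ vanishes and $|\ddot x|\le C(S+\lambda)^{-2}$. The velocity therefore changes by at most $C/S<\rho$. So the solution continues along the whole half-line, and its velocity converges to a point within $2\rho$ of $v$. For small $\rho$ this point lies in $\mathcal V$, and Theorem 1.1 applies. ∎

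## 5. The elementary continuations

In this section $(a,v)$ ranges over a compact subset of $E\times\mathcal V$, and $\varepsilon$ is small.

### 5.1. The flip

**Lemma 5.1.** *Let $b,\tau$ be the impact vector and the collision time of side $j$. Put $B=b\cdot b$ and $\beta=|B|^{1/2}$. Suppose that $\beta\ge C^{-1}\delta$, and that some root of side $j$ is at distance at least $C^{-1}$ from the roots of the other sides. Then $X_\varepsilon(a,v,u)$ leads at bounded cost to an end $X_\varepsilon(a',v',u')$ with*
$$v'-v=\frac{2\varepsilon}{u_jB}\,\iota_j(b)+O(\varepsilon^2\beta^{-8}),\tag{5.1}$$
$$a'-a=-\tau(v'-v)+\varepsilon\log|B|\;u_j^{-3}\,\iota_j(v_j)+O(\varepsilon).\tag{5.2}$$
*Here $(u_j',u_k',u_l')$ is close to $(-u_j,u_k,u_l)$.*

We call this continuation a *flip* of side $j$. The error in (5.1) is always $O(\varepsilon)$. If the six roots are uniformly separated, a flip changes $(a,v)$ only by $O(\varepsilon)$.

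*Proof.* The roots of side $j$ are $\tau\pm i\sqrt B/u_j$. From the distinguished root, draw a ray that makes an angle at least $\pi/5$ with the direction of each of the other five roots.

The path $\Gamma$ starts at $T$, follows $|t|=T$ to this ray, and comes in along the ray. It then turns once around the root, on a circle whose radius is a small fixed multiple of $\beta$, and returns the same way. For the free motion $x^0=a+tv$ we have, on $\Gamma$,
$$|r_j|\ge C^{-1}\beta,\qquad|r_k|,|r_l|\ge C^{-1}.$$

Within a small multiple of $\beta^2$ of $x^0$, we therefore have $|F|\le C\beta^{-3}$ and $|DF|\le C\beta^{-5}$. Since $\varepsilon\beta^{-5}=O(\delta^3)$, the true solution continues along $\Gamma$ with
$$|x-x^0|+|\dot x-v|\le C\varepsilon\beta^{-3}.$$
Only $r_j$ changes sign. By Lemma 2.1(3), the result is an end.

On the half-line $[T,\infty)$, both ends satisfy $|x-x^0|\le C\varepsilon\beta^{-3}t$, and there $|DF|\le Ct^{-3}$. Hence
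$$v'-v=\varepsilon\int F(x^0)\,dt+O(\varepsilon^2\beta^{-8}),$$
where the integral runs from $+\infty$ to $T$, along $\Gamma$, and back to $+\infty$. Sides $k$ and $l$ contribute nothing, by Cauchy's theorem. For side $j$ we have $r_j^2=u_j^2(t-\tau)^2+B$ along $x^0$, and
$$\int\frac{x_j^0}{r_j^3}\,dt=\frac{(t-\tau)\,b}{B\,r_j}-\frac{v_j}{u_j^2r_j}.$$
This primitive starts at $b/(u_jB)$ and ends at $-b/(u_jB)$, which proves (5.1).

Next, at $t=T$ the quantity $x-(t-\tau)\dot x$ equals $a+\tau v+O(\varepsilon)$ before the flip and $a'+\tau v'+O(\varepsilon)$ after it. Its change along $\Gamma$ is
$$\varepsilon\,\iota_j\Big(\int_\Gamma\frac{(t-\tau)x^0_j}{r_j^3}\,dt\Big)+O(\varepsilon).$$
With $\phi=r_j+u_j(t-\tau)$, the integrand has the primitive
$$-\frac{x_j^0}{u_j^2r_j}+\frac{v_j}{u_j^3}\log\phi .$$
The initial value $\phi_0$ of $\phi$ is bounded above and below, and the final value is $-B/\phi_0$.

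It remains to bound the variation of $\arg\phi$. We have $2u_j(t-\tau)=\phi-B/\phi$. So $\phi$ maps each segment or circular arc of $\Gamma$ injectively into a real algebraic curve of degree at most four. Almost every line through the origin meets such a curve at most four times, and hence the variation is bounded. Thus $\log\phi$ changes by $\log|B|+O(1)$, which proves (5.2). ∎

### 5.2. The slide

**Lemma 5.2.** *Let $\sigma\in\mathcal S(v)$ be bounded, and let $u,\tilde u$ be any two choices of the square roots. Then $X_\varepsilon(a,v,u)$ leads at cost $C/\varepsilon$ to an end with parameters*
$$(a+A(\sigma)v,\ v,\ \tilde u)+O(\varepsilon).$$

We call this continuation a *slide* by $\sigma$.

*Proof.* By (2.3), for bounded real $\lambda$ we can add $\lambda A(iu^{-3})v+O(\varepsilon)$ to $a$ at cost $C/\varepsilon$. We call this a translation by $\lambda$.

Let $D(a,v)$ be the product of the squared differences of the six roots. It is a homogeneous polynomial of degree 30 in $a$. By Definition 2.2(ii), the polynomial
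$$\lambda\mapsto D(a+\lambda A(iu^{-3})v,\ v)$$
has leading coefficient bounded away from zero. Given a bounded number of points $a$, we can therefore choose one $\lambda\in[0,1]$ for which all the translated points have uniformly separated roots.

Suppose first that $\tilde u=u$. Changing the signs of the sides $1,2,1,2$ in turn gives choices $u^{0}=u,\ u^1,\ u^2,\ u^3,\ u^4=u$. The vectors $i(u^n)^{-3}$ span $\mathcal S(v)$ over $\mathbb R$. Write
$$\sigma=\sum_{n=0}^3\lambda_n\,i(u^n)^{-3}$$
with bounded real coefficients.

We translate by $\lambda_0+\lambda,\ \lambda_1,\ \lambda_2,\ \lambda_3,\ -\lambda$, and perform the four flips between these translations. The parameter $\lambda$ shifts all four flip points by $\lambda A(iu^{-3})v$, and we choose it as above. Then each flip changes $(a,v)$ by $O(\varepsilon)$, and the lemma follows in this case.

In general, we first change $u$ to $\tilde u$ by at most three flips. Each is preceded by a translation to a point with uniformly separated roots. Up to $O(\varepsilon)$, this only changes $\sigma$ by a bounded element of $\mathcal S(v)$, and we are back in the first case. ∎

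## 6. The acceleration

### 6.1. One step near binary collision

Let $v$ lie in a compact subset of $\mathcal V$ on which $\mathcal L_k$ and $\mathcal L_l$ have distinct directions. Let $s$ be bounded and aimed at $j$, with $|s_j-s_k|$ bounded below. Put
$$g=a-A(s)v,$$
and suppose that $\varepsilon$ and $|g|$ are small. We write $\Delta$ for the change of a quantity under a continuation, with $s$ held fixed.

**Lemma 6.1.** *Each of the following is achieved at cost $C/\varepsilon$, with the signs of $u$ restored at the end.*

1. *For any $\theta$ with $|\theta|=1$,*
$$\Delta v=\kappa\theta\,Y_j(v)+O(\varepsilon),\qquad\Delta g=O(\varepsilon+\kappa|g|).$$
2. *If $|c(a,v)|\le C\varepsilon$,*
$$\Delta v=O(\varepsilon),\qquad\Delta g=4\varepsilon\log\delta\;u_j^{-3}\,\iota_j(v_j)+O(\varepsilon+\kappa|g|).$$

*Proof.* Write the impact vector of side $j$ as $\lambda_0\nu_j+w$, where $w$ is orthogonal to $\Pi(v)$. Then $|\lambda_0|+|w|\le C|g|$. The orthogonal complement of $\Pi(v)$ is nondegenerate and has dimension at most one, so $|w|^2\le C|w\cdot w|$.

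*Item 1.* Let $\lambda$ be a root of largest modulus of the quadratic equation
$$B:=\lambda^2\,\nu_j\cdot\nu_j+w\cdot w=\frac{4\delta\lambda}{u_j\theta}.\tag{6.1}$$
The sum and the product of the roots show that $|\lambda|$ is comparable to $\delta+|w|$. Put $b^\pm=\pm\lambda\nu_j+w$. Then
$$b^\pm\cdot b^\pm=B,\qquad|b^\pm|\le C|\lambda|,\qquad|B|\ge C^{-1}\delta|\lambda|\ge C^{-1}\delta^2 .$$
Within distance $O(\kappa)$ of $b^\pm$, it follows that $b\cdot b=B(1+O(\kappa/\delta))$. There the function $b/(b\cdot b)$ has size $O(\delta^{-1})$ and derivative $O(\delta^{-2})$.

Since $\mathcal L_k$ and $\mathcal L_l$ have distinct directions, $\sigma_k-\sigma_l$ takes every complex value on $\mathcal S(v)$. By (2.7) there are $\sigma^\pm\in\mathcal S(v)$, of size $O(|g|+\delta)$, such that side $j$ of the free motion $a+A(\sigma^\pm)v+tv$ has impact vector $b^\pm$.

We perform five continuations: slide by $\sigma^+$, flip side $j$, slide by $\sigma^--\sigma^+$, flip side $j$, and slide by $-\sigma^-$. The slides keep the signs of $u$. When the velocity has changed, we replace the slide vector by the nearest element of the current space $\mathcal S$.

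At both flips, the roots of side $j$ are close to the double root (2.8), and hence away from the other roots. So Lemma 5.1 applies. The first flip changes $(a,v)$ by $O(\varepsilon/\delta)=O(\kappa)$. The two flips therefore take place at impact vectors $b^\pm+O(\kappa)$, with opposite signs of $u_j$. By (5.1) and (6.1),
$$\Delta v=\frac{2\varepsilon}{u_jB}\,\iota_j(b^+-b^-)+O(\varepsilon+\varepsilon\kappa\delta^{-2})=\kappa\theta\,Y_j(v)+O(\varepsilon).$$

We turn to $g$. In a flip, the velocity changes by $\iota_j(w')+O(\varepsilon)$ with $|w'|\le C\kappa$. The collision time differs from that in (2.8) by $O(|g|+\delta)$. By (5.2) and (2.8), the flip changes $g$ by
$$\varepsilon\log|B|\;u_j^{-3}\,\iota_j(v_j)+O\big(\varepsilon+\kappa(|g|+\delta)\big),\tag{6.2}$$
with the current sign of $u_j$. The two logarithmic terms cancel.

The three slide vectors add up to zero, and $v$ varies by $O(\kappa)$. So the slides together contribute $O(\varepsilon+\kappa(|g|+\delta))$ to $\Delta g$. Since $\kappa\delta=\varepsilon$, item 1 follows.

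*Item 2.* Now $|w|\le C\varepsilon$, by (2.6). We use the same five continuations with $\lambda=\delta$, but let the second and third slides restore the original sign of $u_j$. The flips take place at impact vectors $\pm\delta\nu_j+O(\kappa)$, with the same sign of $u_j$. The two changes of velocity cancel up to $O(\varepsilon)$. The two logarithmic terms in (6.2) add, and $\log|B|=2\log\delta+O(1)$. ∎

### 6.2. Proof of Proposition 3.3

Consider one move, of type $j$ and time $\theta\ne0$, from $\hat v^0$ to $\hat v^1$. Represent the lines it carries by a bounded $s$ aimed at $j$, with $|s_j-s_k|\ge1$.

Starting from an end with $v$ near $\hat v^0$ and small $g$, apply Lemma 6.1(1) with the direction $\theta/|\theta|$ a total of $\lfloor|\theta|/\kappa\rfloor$ times. The velocities follow Euler's scheme for the move, with step $\kappa$ and an additional error $O(\varepsilon)$ per step. Since $\varepsilon/\kappa=\delta$ and $\kappa\le\delta$, the discrete Gronwall inequality gives final values with
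$$|v'-\hat v^1|\le C(|v-\hat v^0|+\delta),\qquad|g'|\le C(|g|+\delta).$$
The corresponding bounds at intermediate steps keep the hypotheses of Lemma 6.1 valid. The cost is at most $C/(\kappa\varepsilon)=C\varepsilon^{-15/8}$.

Before the first move, between moves, and after the last move, we must pass from one representative of a triple of lines to another. The two differ by a bounded element of $\mathcal S(\hat v)$, where $\hat v$ is the current point of the chain. This element lies within $C|v-\hat v|$ of $\mathcal S(v)$. So Lemma 5.2 makes the passage, with error $O(|v-\hat v|+\varepsilon)$ in $a$ and $O(\varepsilon)$ in $v$.

Composing these finitely many estimates proves the proposition. All constants depend only on the compact sets involved and on the number of moves. ∎

### 6.3. Proof of Proposition 3.4

After a rescaling, the given end is $X_1(a,v,u)$. The rescaling $\mathcal R_{\varepsilon,\varepsilon}$ turns it into an end with coupling constant $\varepsilon$, the same $(v,u)$, position parameter $O(\varepsilon\log\varepsilon^{-1})$ and angular momentum $O(\varepsilon)$.

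*Step 1: reaching $\mathcal V'$.* Suppose that $v\notin\mathcal V'$, so that all ratios $u_j^3/u_k^3$ are real. Using (2.3), we bring the position parameter to $A(iu^{-3})v+o(1)$ as $\varepsilon\to0$, without changing $v$. By Definition 2.2(ii), the six roots are then uniformly separated.

The impact vector of side $j$ is $\lambda\nu_j+o(1)$, where $\lambda=-im_j(u_k^{-3}-u_l^{-3})\neq0$. We flip side $j$. By (5.1) and (2.5), the change of $\log(\omega_k/\omega_j)$ is
$$-\frac{4\varepsilon m_k}{\lambda u_ju_k^2}+o(\varepsilon),\qquad\text{where}\quad\lambda u_ju_k^2=-im_j\,\frac{u_j}{u_k}\Big(1-\frac{u_k^3}{u_l^3}\Big).$$
The cube of $u_j/u_k$ is real, so $u_j/u_k$ is not purely imaginary. Hence the leading term is not real, and for small $\varepsilon$ the new velocity lies in $\mathcal V'$.

We fix such an $\varepsilon$ and start again from the new end. Thus we may assume that the velocity $v^0$ of the given end lies in $\mathcal V'$.

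*Step 2: separating the lines.* Choose $j$ so that $\mathcal L_k$ and $\mathcal L_l$ have distinct directions. Define $s^0$ by $s^0_j=-u_j^{-3}$ and $s^0_k=s^0_l=0$. The lines $\mathcal L_k$ and $\mathcal L_l$ of $s^0$ meet only at $0$, and $0\notin\mathcal L_j$. So $s^0$ is nonconcurrent.

Rescale by $\mathcal R_{\varepsilon,\varepsilon}$ and slide by $is^0\in\mathcal S(v^0)$. Then apply Lemma 6.1(2) a total of $N=\lfloor1/\kappa\rfloor$ times. After $n$ steps we use the aimed vector
$$s=(i-4n\varepsilon\log\delta)\,s^0 .$$
The velocity stays within $O(\delta)$ of $v^0$. The update of $s$ absorbs the logarithmic term, so $g$ changes by $O(\varepsilon+\kappa|g|)$ per step. Hence $g$ remains $O(\delta)$.

Finally we slide back, by an element of the current space $\mathcal S$ within $O(\delta)$ of $-is^0$. We arrive at
$$v=v^0+O(\delta),\qquad a=L\,A(s^0)v^0+O(\delta),\qquad L=4N\varepsilon\log\delta^{-1}\sim4\delta\log\delta^{-1}.$$
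Apply $\mathcal R_{1/L,1/L}$. As $\varepsilon\to0$, the new coupling constant $\varepsilon/L$ tends to zero. Since $\delta/L\to0$, formula (2.4) shows that the new position parameter tends to $A(s^0)v^0$. ∎

## 7. The controllability of the limit model

In this section we prove Proposition 3.2. Write $Q=Q(\Pi,h)$ and $Q'=Q\cap\mathcal V'$.

### 7.1. The velocities

**Lemma 7.1.** *Any two points of $Q'$ are joined by a chain.*

*Proof.* We first show that $Q'$ is connected. By (2.5), the map $v\mapsto\omega$ is a submersion of $Q$ to the complex plane $\sum\mu_j\omega_j=2h$. On $Q\setminus Q'$, both $\zeta=\omega_1/\omega_3$ and $\zeta'=\omega_2/\omega_3$ have positive cubes.

If $h\neq0$, then $(\zeta,\zeta')$ are local coordinates on that plane, so the condition has real codimension two. If $h=0$, then $\zeta'=-(\mu_3+\mu_1\zeta)/\mu_2$. In this case $\zeta$ lies on one of three rays from $0$ and on one of three rays from $-\mu_3/\mu_1$. No two of these rays overlap, so only finitely many $\zeta$ occur, and the real codimension is again two. Hence $Q'$ is connected.

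Moves are reversible, so being joined by a chain is an equivalence relation. It suffices to show that its classes are open. At a point of $\mathcal V''$ this follows from the independence of the $Y_j$.

At a point of $Q'$ where $\mathcal L_k$ and $\mathcal L_l$ have the same direction, moves of type $k$ are allowed. They fix $\omega_k$ and change $\omega_l$ at a nonzero rate. So a suitable short move takes this point, and all nearby points, into $\mathcal V''$. The class is therefore open at this point too. ∎

### 7.2. Proof of Proposition 3.2

Chains act linearly and invertibly on triples of lines, and they preserve concurrency. By Lemma 7.1, it therefore suffices to study closed chains at one point $v$. We choose $v\in Q\cap\mathcal V''$ with $2h-\mu_j\omega_j\neq0$ for all $j$.

Fix a triangle $\mathsf T$, that is, a nonconcurrent triple of lines at $v$. Every triple at $v$ has the form $\lambda\mathsf T+z$ for unique $\lambda\in\mathbb R$ and $z\in\mathbb C$. The concurrent triples are those with $\lambda=0$, and closed chains fix them.

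If a closed chain carries $\mathsf T$ to $\lambda\mathsf T+z$, we associate with it the map $\zeta\mapsto\lambda\zeta+z$ of $\mathbb C$. These maps form a group $\mathcal H$. The proposition follows once we show that $\mathcal H$ contains all such maps with $\lambda>0$.

*Step 1: collapsing the triangle.* Fix $j$. Consider the curve
$$O=\{v'\in E:\ v'_j\in\Pi,\ v'_j\cdot v'_j=\omega_j,\ \xi_j(v')=\xi_j(v)\}.$$
It is a copy of $\mathbb C^*$. All but finitely many of its points lie in $Q$, and at those points $Y_j$ spans its tangent line.

On $O$, the sum $M=\mu_k\omega_k+\mu_l\omega_l$ is a nonzero constant. By (2.5), $\zeta=\omega_k/\omega_l$ is then a nonconstant rational function on $O$.

The three rays $\zeta^3>0$ cut the plane into three open sectors. Let $U$ be the component containing $v$ of the preimage of one of them, taken in the Riemann sphere that compactifies $O$. Every point of $U\cap Q$ can be reached from $v$ by moves of type $j$. Since $U$ maps onto its sector, its boundary contains a regular arc in $Q$ lying over a nonreal ray.

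Along this arc, the argument of $\omega_l=M/(\mu_l+\mu_k\zeta)$ is strictly monotone. So the common direction of $\mathcal L_k$ and $\mathcal L_l$ varies along the arc. After shortening the arc, we may assume that this direction is never that of $\mathcal L_j$.

Let $\hat v$ be a point of the arc, and let $v(\alpha)\in U\cap Q$ tend continuously to $\hat v$ as $\alpha\downarrow0$. We go from $v$ to $v(\alpha)$ by moves of type $j$. We return by the perturbation, given by Lemma 3.1, of a fixed chain from $\hat v$ to $v$. This defines a continuous family $f_\alpha\in\mathcal H$.

At $v(\alpha)$, the lines $\mathcal L_k$ and $\mathcal L_l$ pass through the vertex of $\mathsf T$ opposite to $\mathcal L_j$. As $\alpha\to0$ they merge into one line, which meets $\mathcal L_j$ at a point $z$. The limit triple is concurrent at $z$, and the return chain keeps it so. Hence $f_\alpha$ tends to the constant map $z$.

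As $\hat v$ runs along the arc, the point $z$ fills a segment of the side $\mathcal L_j$ of $\mathsf T$.

*Step 2: the group.* Using two values of $j$, we obtain three continuous families in $\mathcal H$ that tend to constant maps $z_1,z_2,z_3$, where the three points are not collinear. Replacing the maps by their squares, we may assume that their ratios $\lambda$ are positive.

Each family takes every sufficiently small positive ratio. So $\mathcal H$ contains maps of every positive ratio. We can also choose $f_1,f_2,f_3$ in the three families, close to their limits, with the same ratio. Then $f_1f_3^{-1}$ and $f_2f_3^{-1}$ are translations by vectors close to $z_1-z_3$ and $z_2-z_3$, which are independent over $\mathbb R$.

Conjugating these translations and taking inverses gives all real multiples of the two vectors. Thus $\mathcal H$ contains all translations, and hence all maps with $\lambda>0$. ∎

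## Appendix A. The ends

*Proof of Lemma 2.1.* Put $x^1=a+tv+\varepsilon\log t\,A(u^{-3})v$, so that $\ddot x^1=\varepsilon F(tv)$. We solve
$$y(t)=\varepsilon\int_t^\infty(t'-t)\big[F(x^1(t')+y(t'))-F(t'v)\big]\,dt',$$
where the integral is taken along the ray through $t$.

For large $T$ and $|y|\le1$, the bracket is $O(|t'|^{-3}\log|t'|)$, and its derivative in $y$ is $O(|t'|^{-3})$. So the right side is a contraction of the unit ball of bounded holomorphic functions on the sector. The fixed point satisfies (2.2) and depends holomorphically on the parameters. This proves item 1.

The map $(a,v)\mapsto(x(T)-T\dot x(T),\dot x(T))$ is holomorphic and within $O(\varepsilon)$ of the identity on a neighborhood of the compact set. Cauchy's estimates and the inverse function theorem give item 3.

For item 2, we have $x/t\to v$ along the half-line, and $r_j/t$ tends to a square root $u_j$ of $\omega_j$. Integrating (2.1) gives $\dot x=v+O(1/|t|)$ and $x=tv+O(\log|t|)$. Therefore
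$$\ddot x=\varepsilon F(tv)+O(|t|^{-3}\log|t|).$$
Integrating twice, we find $a$ such that $y=x-X_\varepsilon(a,v,u)$ and $\dot y$ tend to zero. Since $|\ddot y|\le C|t|^{-3}|y|$, two more integrations show that $y=0$ for large $|t|$. ∎

## Appendix B. The generic velocities of zero energy

*Proof of Lemma 2.3.* Consider the irreducible cone of velocities with components in $\Pi$ and $h=0$. We have
$$2h=\frac{m_km_l}{m_k+m_l}\,\omega_j+m_j(m_k+m_l)\,\xi_j(v)\cdot\xi_j(v).$$
Taking $v_j$ and $\xi_j(v)$ orthogonal and nonisotropic shows that each inequality in Definition 2.2(i) holds somewhere on the cone. So all of them hold on a connected Zariski open subset $\mathcal C$.

Choose linear coordinates $z,w$ on $\Pi$ in which the quadratic form is $zw$. For $a=A(s)v$, the roots of side $j$ are $-z(a_j)/z(v_j)$ and $-w(a_j)/w(v_j)$. These are linear forms in $s$ whose coefficients are rational in $v$.

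For $v\in\mathcal C$, the six forms are pairwise distinct. The two forms of side $j$ differ when $s_k\neq s_l$, by (2.7). They differ from the forms of the other sides when $s$ is aimed at $j$.

Suppose that condition (ii) fails everywhere on $\mathcal C$. Then, for some local choice of the square roots, there is an identity
$$\sum_jf_j(v)\,u_j^{-3}=0$$
with rational functions $f_j$ that are not all zero. The identity persists under continuation in $\mathcal C$.

For each $j$, there is a loop in $\mathcal C$ that changes the sign of $u_j$ only. To see this, consider the velocities
$$z(v_j)=z_j,\qquad w(v_j)=\mu_kz_k-\mu_lz_l,\qquad z_1+z_2+z_3=0 .$$
They lie on the cone. At $(z_j,z_k,z_l)=(0,1,-1)$, only one of the six coordinates vanishes, namely $z(v_j)$. A small loop of $z_j$ around $0$, perturbed into $\mathcal C$, has the required property.

It follows that every $f_j$ vanishes, which is a contradiction. ∎
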